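\documentclass[12pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{fact}{Fact}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\RG}{\mathsf{RG}}
\newcommand{\QRG}{\mathsf{QRG}}
\newcommand{\PAR}{\mathsf{PAR}}
\newcommand{\PSPACE}{\mathsf{PSPACE}}
\newcommand{\EXP}{\mathsf{EXP}}
\newcommand{\FF}{\mathbb F}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}
\allowdisplaybreaks

\begin{document}

\title{Bounded arbitrage and refereed games with few rounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the power of refereed games, classical and quantum, as a function of the number of rounds. With any constant number of rounds they decide exactly the languages in $\PSPACE$. This was known for one round and left open for more. With $r\geq 2$ rounds they decide exactly the languages that have uniform circuits of exponential size and depth $n^{O(r)}$. The upper bound rests on a duality between the gain from arbitrage with normalized stakes and the distance to a legal move. The duality lets us certify nearly optimal play by two bets of bounded size, which can be computed recursively.
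\end{abstract}

\section{Introduction}

Feige and Kilian (1997) studied how much a polynomial-time referee can learn from two competing experts. One expert claims that a statement is true, the other that it is false, and the referee questions each of them in private before naming a winner. They proved that such games decide exactly the languages in $\PSPACE$ when there is one round of questions and answers, and exactly those in $\EXP$ when there are polynomially many rounds.\footnote{The upper bound of $\EXP$ comes from Koller and Megiddo (1992).} Both results survive when the messages are quantum, by Gutoski and Wu (2013) and Gutoski and Watrous (2007), respectively. The cases in between were left open. In particular, writing $\RG(k)$ and $\QRG(k)$ for the classical and quantum classes with $k$ turns (a round is two turns), the complexity of both classes for constant $k\geq 3$ is recorded as unknown in Gutoski and Wu (2013); see also Gutoski (2013). To our knowledge, no upper bound better than $\EXP$ has been given, even for classical games with two rounds.

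We settle this problem by proving that
\begin{align}\label{eq:intro1}
\RG(k)=\QRG(k)=\PSPACE\qquad\text{for every constant }k\geq 2.
\end{align}
The same argument covers a growing number of rounds. Let $\RG[r]$ and $\QRG[r]$ be the classes with $r=r(n)\geq 2$ rounds on inputs of length $n$, and let $\PAR[r]$ be the class of languages with uniform circuits of size $2^{n^{O(1)}}$ and depth $n^{O(r)}$. Then
\begin{align}\label{equation:intro2}
\RG[r]=\QRG[r]=\PAR[r].
\end{align}
Each round is thus worth a polynomial factor of parallel time, and quantum messages add nothing.

Our language of arbitrage comes from Nascimento (2023). That paper identifies the distance between two convex sets of probabilities with the largest sure gain from bets with normalized stakes. It concludes that behavior allowing little arbitrage is close to behavior that is exactly rational. A similar duality applies to the moves of a player. Instead of choosing a move, the player announces its outcome, and a bettor tries to profit from any change in the part of the game that the player cannot touch. If the bettor gains little, the announcement is close to the outcome of a legal move. Since the stakes are bounded, the player can learn a good announcement in a number of steps that is polynomial in the \emph{logarithm} of the size of the game.

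The bets placed during this process have a second use. Their average is what we call a \emph{cover}: a bet whose price bounds the chances of the opponent, whatever happened earlier in the game. We compute a cover $H^A$ for one player and a cover $H^B$ for the other whose prices at the current state $\psi$ satisfy
\begin{align}\label{eq:intro3}
H^A[\psi]+H^B[\psi]\leq 1+\epsilon .
\end{align}
Such a pair determines the value of the game up to $\epsilon$. It is also the feedback that the previous mover needs in order to learn, so the procedure can call itself.

The closest earlier work is Gutoski and Wu (2013), which followed the proof of $\mathsf{QIP}=\PSPACE$ by Jain et al.\ (2011). They give a $\PSPACE$ bound for games in which the referee deals first with one player, then with the other, and never returns to the first. Our treatment of a single block of moves follows theirs: consistency constraints become penalties, the penalized problem is handled by matrix multiplicative weights, and the result is rounded. What we add is the recursion on pairs of covers, together with a truncation that keeps their stakes from growing. This allows the referee to go back and forth between the players.\footnote{The recursion has a classical ancestor in Burch et al.\ (2014), where regret minimization in the opening of a game is fed with counterfactual values from solved subgames. Covers are also akin to the vector payoffs of the dual game in De Meyer (1996).} The lower bound in (\ref{equation:intro2}) is an adaptation of the protocols of Feige and Kilian (1997), and we include it to show that the upper bound is tight.

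Section \ref{sec:setting} describes the games and the complexity classes. Section \ref{sec:general} presents the duality, the covers, and the algorithm behind (\ref{eq:intro3}). Section \ref{sec:applications} derives (\ref{eq:intro1}) and (\ref{equation:intro2}), and Section \ref{sec:conclusion} discusses what remains open. The proofs are collected in Appendix~A.

\section{Setting}\label{sec:setting}

All spaces are finite-dimensional complex Hilbert spaces with a fixed orthonormal basis. We write $VM$ for $V\otimes M$, and we identify an operator on some of the factors with its extension by the identity. The operator, trace and Hilbert--Schmidt norms are $\norm{\cdot}$, $\norm{\cdot}_1$ and $\norm{\cdot}_2$, and $\ip{X}{Y}=\Tr X^*Y$. A \emph{contraction} is an operator of norm at most one. The \emph{marginal} on $W$ of a vector $\psi\in WX$ is the partial trace $\Tr_X\psi\psi^*$. We view a Hermitian operator $H$ as a bet, and call $H[\psi]=\ip{\psi}{H\psi}$ its \emph{price} at $\psi$.

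A \emph{game} between Alice and Bob consists of a space $V$ for the memory of the referee, a message space $M$, a unit vector $\psi_0\in VM$, unitary operators $G_1,\dots,G_J$ on $VM$, and an orthogonal projection $\Pi$ on $VM$. Each move $1,\dots,J$ is assigned to one of the players. The players have private memories $A$ and $B$, which are initially one-dimensional, and the state of play is a vector in $VMAB$, initially $\psi_0$. If move $i$ belongs to Alice, she applies an isometry $MA\to MA'$ of her choice, her memory becomes $A'$, and the referee then applies $G_i$. The moves of Bob are similar. If the final state is $\psi_{\mathrm{end}}$, Alice wins with probability $\norm{\Pi\psi_{\mathrm{end}}}^2$, and otherwise Bob wins.

A strategy is a list of isometries, one for each move of the player. There is no bound on the size of the memories, so this includes randomized strategies and arbitrary quantum channels. The \emph{value} $v$ is the supremum of the winning probabilities that Alice can guarantee. By the minimax theorem of Gutoski and Watrous (2007), it is also the infimum of those to which Bob can hold her. A \emph{phase} is a maximal block of consecutive moves of the same player.

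Throughout, $r=r(n)$ is a positive integer that is bounded by a polynomial in $n$ and computable in time polynomial in $n$. In a \emph{round}, the referee sends a private question to each player and receives a private answer from each. A language $L$ is in $\RG[r]$ if some probabilistic polynomial-time referee, on an input $x$ of length $n\geq 2$, plays a game of $r(n)$ rounds with $v\geq 2/3$ when $x\in L$ and $v\leq 1/3$ when $x\notin L$. The class $\QRG[r]$ is defined in the same way with quantum messages and a referee given by polynomial-time generated circuits of Toffoli, Hadamard and phase gates. We write $\QRG^*[r]$ for the class in which the quantum referee may use $2r(n)$ phases, each with polynomially many moves. The order of the moves and the sizes of the registers depend only on $n$. A round can be played as two moves, so\footnote{For the first inclusion, the quantum referee keeps a copy of every question and every answer in the standard basis. The answers of a quantum player then follow a classical randomized strategy.}
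\begin{align}\label{eq:inclusions}
\RG[r]\subseteq \QRG[r]\subseteq \QRG^*[r].
\end{align}

A matrix is \emph{dyadic} if the real and imaginary parts of its entries are dyadic rationals. After the Hadamard gate is multiplied by the irrelevant scalar $e^{i\pi/4}$, the data of a quantum referee are dyadic.

Boolean circuits have bounded fan-in, and a family is \emph{uniform} if its members can be generated in space polynomial in the logarithm of the bound on their size. The class $\PAR[r]$ consists of the languages decided by circuits of size $2^{n^{O(1)}}$ and depth $n^{O(r(n))}$ that can be generated in space $n^{O(1)}$. A computation is \emph{fast} in some parameters if it has uniform circuits of size polynomial in these parameters and depth polynomial in their logarithms.

\section{The general result}\label{sec:general}

Suppose that Alice is about to move at the state $\psi$, and let $W=VB$ be the part of the game that is out of her reach. No legal move changes the price of a bet $F$ on $W$. If she announces the outcome $\phi$ and $F[\phi]>F[\psi]$, then buying $F$ before the move and selling it afterwards is an arbitrage.

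For probability distributions, the largest such gain with stakes in $[-1,1]$ is the $\ell_1$ distance from the announced distribution to the convex set of distributions with the correct marginal. This is an instance of the duality in Nascimento (2023, Theorem 1). We need its counterpart for operators. The inequality below is a form of the theorem of Uhlmann (1976), and we state it with contractions, which represent moves in which the player may give up.

\begin{proposition}\label{prop:duality}
Let $\psi\in WX$ and $\phi\in WY$ have norm at most one. Then
\begin{align}\label{eq:duality}
\min_{K}\norm{K\psi-\phi}^2\leq \max_{F}\big(F[\phi]-F[\psi]\big),
\end{align}
where $K$ ranges over the contractions $X\to Y$ and $F$ over the Hermitian contractions on $W$. If $\psi$ and $\phi$ are dyadic and $\tau\in(0,1)$, then one can compute dyadic $K$ and $F$ of this kind with
\begin{align}\label{eq:dualitytau}
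\norm{K\psi-\phi}^2\leq F[\phi]-F[\psi]+\tau .
\end{align}
The computation is fast in $1/\tau$, the dimensions, and the number of bits of the entries.
\end{proposition}

The distance appears squared in (\ref{eq:duality}), and this has a cost.

\begin{example}
Let $W=X=Y=\mathbb C^2$, $\psi=e_0\otimes e_0$, and $\phi=\sqrt{1-s}\,e_0\otimes e_0+\sqrt s\,e_1\otimes e_1$. The largest gain from arbitrage is $2s$. If $H$ is the projection onto the line through $e_0\otimes e_0+e_1\otimes e_1$, then $H[K\psi]\leq \frac12$ for every contraction $K$, whereas $H[\phi]=\frac12+\sqrt{s(1-s)}$. So no fixed multiple of the gain offsets the advantage of the false announcement for all $s>0$.\qed
\end{example}

We therefore accept a small relative error. For $H\geq 0$ and $\delta>0$, the triangle inequality for $\norm{H^{1/2}\,\cdot\,}$ gives
\begin{align}\label{eq:relative}
H[\phi]\leq (1+\delta)H[\chi]+(1+1/\delta)\norm{H}\,\norm{\phi-\chi}^2 .
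\end{align}
Together with (\ref{eq:duality}), this says that stakes of order $\norm{H}/\delta$ deter false announcements. The bets $H$ to which we apply it are the following.

\begin{definition}[Cover]
Fix a stage of the game and a memory space $B$. An operator $H\geq0$ on $VMB$ is a cover for Bob if he has a continuation strategy such that
\[
\norm{\Pi\phi_{\mathrm{end}}}^2\leq H[\phi]
\]
for every space $A$, every vector $\phi\in VMAB$, and every continuation strategy of Alice. Here $\phi_{\mathrm{end}}$ is the final vector when play resumes from $\phi$. A cover for Alice is an operator on $VMA$ defined in the same way, with the players exchanged and $I-\Pi$ in place of $\Pi$.
\end{definition}

A single strategy has to work for all $\phi$. For this reason, a cover that was computed with one history in mind remains valid when the opponent has deviated from that history. The next proposition lists the ways in which we build covers. It holds equally with the players exchanged.

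\begin{proposition}\label{prop:covers}
Covers for Bob have the following properties.
\begin{enumerate}
\item[(i)] At a fixed stage and with a fixed memory, an average of covers is a cover, and so is any operator that dominates a cover.
\item[(ii)] Suppose that move $i$ belongs to Bob and that $H$ is a cover after $G_i$, with memory $B'$. For every contraction $K\colon MB\to MB'$, the operator $K^*G_i^*HG_iK+I-K^*K$ is a cover before move $i$.
\item[(iii)] Suppose that move $i$ belongs to Alice and that $H$ is a cover after $G_i$. Every operator $\Lambda$ on $VB$ with $\Lambda\geq G_i^*HG_i$ is a cover before move $i$.
\item[(iv)] If $H$ is a cover and $\delta>0$, then so is $g(H)$, where $g(x)=(1+\delta)\min\{x,1/\delta\}$.
\end{enumerate}
\end{proposition}

Item (iv) caps the stakes at $1+1/\delta$ and raises the price by a factor of at most $1+\delta$. Without it, the use of (\ref{eq:relative}) would multiply the stakes by at least $1/\delta$ in every phase. We can now state the general result.

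\begin{theorem}\label{thm:general}
Consider a game with $m$ phases of at most $\ell$ moves each, with $N=\dim VM\geq 2$, and with dyadic data whose entries have at most $b$ bits. Let $\epsilon\in(0,1)$ and $\lambda=2m\ell b(\log_2N)/\epsilon$. There are uniform circuits of depth $\lambda^{O(m)}$ and size $(\lambda N)^{O(m)}$ that compute a cover $H^A$ for Alice and a cover $H^B$ for Bob at the start of the game such that
\[
H^A[\psi_0]+H^B[\psi_0]\leq 1+\epsilon .
\]
\end{theorem}

By the definition of a cover, $1-H^A[\psi_0]\leq v\leq H^B[\psi_0]$. This gives the form of the theorem that we use below.

\begin{corollary}\label{cor:value}
Within the bounds of Theorem \ref{thm:general}, one can compute a number $\hat v$ with $v\leq \hat v\leq v+\epsilon$.
\end{corollary}

\section{Applications}\label{sec:applications}

\subsection{A constant number of rounds}

For a polynomial-time referee the dimension $N$ is exponential in the length of the input, but $\lambda$ is polynomial. Corollary \ref{cor:value} then gives an upper bound for every number of phases.

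\begin{proposition}\label{prop:upper}
We have $\QRG^*[r]\subseteq\PAR[r]$. This remains true if $2/3$ and $1/3$ are replaced by polynomial-time computable thresholds that differ by at least $n^{-O(1)}$.
\end{proposition}

We combine this with two published results. Borodin (1977) shows that circuits of polynomial depth that can be generated in polynomial space decide only languages in $\PSPACE$. Feige and Kilian (1997) show that every language in $\PSPACE$ has a one-round classical refereed game in which the player who is right wins with probability at least $9/10$.\footnote{Their error probability is in fact exponentially small.}

\begin{theorem}\label{thm:constant}
For every constant $r\geq 1$,
\[
\RG[r]=\QRG[r]=\QRG^*[r]=\PSPACE.
\]
In particular, $\RG(k)=\QRG(k)=\PSPACE$ for every constant number of turns $k\geq 2$.
\end{theorem}

The case $r=1$ of Theorem \ref{thm:constant} is the theorem of Gutoski and Wu (2013). For larger $r$, the statement about $\QRG^*[r]$ says that the referee may exchange polynomially many messages with the players without leaving $\PSPACE$, provided that the number of switches from one player to the other is bounded.

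\subsection{A growing number of rounds}

The depth in Theorem \ref{thm:general} grows by a polynomial factor with each phase. A classical referee can make use of all of it. The referee searches for a layer of the circuit at which the players begin to disagree, and each round shortens the search interval by a polynomial factor.

\begin{proposition}\label{prop:lower}
If $r(n)\geq 2$ for all $n$, then $\PAR[r]\subseteq\RG[r]$.
\end{proposition}

The two bounds match, and we obtain the characterization announced in the Introduction.

\begin{theorem}\label{thm:rounds}
If $r(n)\geq 2$ for all $n$, then
\[
\RG[r]=\QRG[r]=\QRG^*[r]=\PAR[r].
\]
\end{theorem}

Taking the union over all polynomials $r$ recovers the equality of both kinds of refereed games with $\EXP$. Since $\PAR[r]$ does not change when $r$ is multiplied by a constant, we also obtain a speedup and an error reduction for quantum games.

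\begin{corollary}\label{cor:speedup}
Let $r(n)\geq2$. A language that has a quantum refereed game with $O(r)$ rounds and an inverse polynomial gap has a classical refereed game with $r$ rounds and error at most $1/3$.
\end{corollary}

\section{Concluding remarks}\label{sec:conclusion}

We replaced the constraints on the moves of a player by bets with bounded stakes, and used the same bets to certify the continuation value. The outcome is a description of refereed games with any number of rounds in terms of parallel time.

Theorem \ref{thm:rounds} does not prove that an unbounded number of rounds gives more than $\PSPACE$. Since $\PAR[r]\subseteq\EXP$, such a proof would separate $\PSPACE$ from $\EXP$. The theorem reduces the question to one about circuits, namely whether superpolynomial depth adds power at exponential size.

Our results also leave aside games with a single turn, in which the players speak once and are asked nothing. For these the $\PSPACE$ upper bound was already known, and we have no matching lower bound. Finally, the algorithm uses the fact that each side is a single player with perfect recall. Gutoski (2013) proves a $\PSPACE$ bound for certain short games between teams of no-signaling players. We do not know whether covers can be adapted to longer games between such teams.

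\appendix

\section{Proofs}

\subsection{Proof of Proposition \ref{prop:duality}}

We first record the numerical operations used in this appendix. Exact sums, tensor products, partial traces and iterated products of dyadic matrices are fast in the dimensions, the number of matrices and the number of bits (Borodin et al., 1983). Arithmetic on rationals is also fast, and so is the approximation of square roots.

\begin{fact}\label{fact:fast}
Let $X$ be a dyadic Hermitian matrix with $\norm{X}\leq C$, where $C\geq1$. Let $f$ be the exponential function, or a $C$-Lipschitz function on $[-C,C]$ whose values at rational points can be approximated fast. Then a dyadic Hermitian matrix within $\tau$ of $f(X)$ can be computed fast in $C$, $1/\tau$, the dimension and the number of bits.
\end{fact}

\begin{proof}
For the exponential, sum $O(C+\log(1/\tau))$ terms of the Taylor series. In the other case, the Bernstein polynomial of $f$ of degree $k$ on $[-C,C]$ is within $C^2/\sqrt k$ of $f$. Replacing the values of $f$ in it by approximations adds at most the error of these approximations, because the Bernstein basis is a partition of unity. In both cases we evaluate the polynomial at $X$ exactly and then round.
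\end{proof}

Turning to the proposition, write $\psi$ and $\phi$ as matrices $\Psi$ and $\Phi$ whose rows are indexed by the basis of $W$. Their marginals on $W$ are $\rho=\Psi\Psi^*$ and $\alpha=\Phi\Phi^*$, and the matrix of $K\psi$ is $\Psi K^{\mathsf T}$. Since $F[\phi]-F[\psi]=\ip{F}{\alpha-\rho}$, the right-hand side of (\ref{eq:duality}) equals $\Delta=\norm{\alpha-\rho}_1\leq 2$.

Let $w=\dim W$ and $\sigma\in(0,1)$, and put $h(x)=(\max\{x,0\}+\sigma^2)^{-1/2}$. Both $h(\rho)\Psi$ and $D=h(\alpha)\Phi$ are contractions, so
\[
K^{\mathsf T}=\Psi^*h(\rho)D
\]
defines a contraction $K$. We have
\[
\Psi K^{\mathsf T}-\Phi=\big(\rho h(\rho)-(\alpha+\sigma^2I)^{1/2}\big)D .
\]
For $x\geq 0$, both $xh(x)$ and $\sqrt{x+\sigma^2}$ are within $\sigma$ of $\sqrt x$. Hence
\[
\norm{K\psi-\phi}\leq \norm{\rho^{1/2}-\alpha^{1/2}}_2+2\sigma\sqrt w .
\]
The inequality of Powers and St{\o}rmer (1970) states that $\norm{\rho^{1/2}-\alpha^{1/2}}_2^2\leq\norm{\rho-\alpha}_1$ for positive semidefinite $\rho$ and $\alpha$. Therefore $\norm{K\psi-\phi}^2\leq\Delta+10\sigma w$. Letting $\sigma\to0$ and using the compactness of the set of contractions, we obtain (\ref{eq:duality}).

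Now let $f(x)=\max\{-1,\min\{1,x/\sigma\}\}$ and $F=f(\alpha-\rho)$. Since $xf(x)\geq|x|-\sigma$, we have $F[\phi]-F[\psi]\geq\Delta-\sigma w$. By Fact \ref{fact:fast} we can compute dyadic matrices within $\sigma$ of $(1-\sigma)K$ and $(1-\sigma)F$, the second of them Hermitian. These are contractions within $2\sigma$ of $K$ and $F$. Substituting them changes $\norm{K\psi-\phi}^2$ by at most $8\sigma$ and $F[\phi]-F[\psi]$ by at most $4\sigma$. So (\ref{eq:dualitytau}) holds when $\sigma$ is the largest power of $1/2$ not exceeding $\tau/(23w)$.

\subsection{Proof of Proposition \ref{prop:covers}}

(i) Let $H_1,\dots,H_T$ be covers, each with its strategy. If Bob has no move left, the claim is immediate. Otherwise he takes as memory the direct sum of the memories used by these strategies. At his next move he applies the isometry whose $t$-th component is $T^{-1/2}$ times the first isometry of the $t$-th strategy. Afterwards he follows the $t$-th strategy on the $t$-th summand. Neither Alice nor the referee acts on his memory, so the summands remain orthogonal, and $\norm{\Pi\phi_{\mathrm{end}}}^2$ is the average of its values under the $T$ strategies. This proves the first assertion, and the second is clear.

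(ii) Bob applies the isometry $MB\to M(B'\oplus B)$ with components $K$ and $(I-K^*K)^{1/2}$. On the first summand he continues with the strategy attached to $H$, and on the second he applies the identity. The two summands contribute at most $H[G_iK\phi]$ and $(I-K^*K)[\phi]$ to $\norm{\Pi\phi_{\mathrm{end}}}^2$.

(iii) Bob uses the strategy attached to $H$. If Alice applies the isometry $U$ at move $i$, then
\[
\norm{\Pi\phi_{\mathrm{end}}}^2\leq H[G_iU\phi]\leq\Lambda[U\phi]=\Lambda[\phi],
\]
because $U$ and $\Lambda$ act on different factors.

(iv) Fix the strategy attached to $H$ and any strategy of Alice. The map $O\colon\phi\mapsto\Pi\phi_{\mathrm{end}}$ is a linear contraction, and $\norm{O\phi}^2\leq H[\phi]$ for all $\phi$. Let $P$ be the spectral projection of $H$ for the interval $[0,1/\delta]$. Then
\begin{align*}
\norm{O\phi}^2&\leq(1+\delta)\norm{OP\phi}^2+(1+1/\delta)\norm{O(I-P)\phi}^2\\
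&\leq(1+\delta)H[P\phi]+(1+1/\delta)\norm{(I-P)\phi}^2=g(H)[\phi].
\end{align*}

\subsection{Proof of Theorem \ref{thm:general}}

We use the regret bound for matrix multiplicative weights (see Arora and Kale, 2016) in the following form. A bar denotes the average over $t=1,\dots,T$, and $\lambda_{\max}$ is the largest eigenvalue.

\begin{fact}\label{fact:mw}
Let $Y_1,\dots,Y_T$ be Hermitian $d\times d$ matrices of norm at most $\Theta$, and let $0<\eta\leq1/\Theta$. Put $E_t=\exp(\eta\sum_{s<t}Y_s)$ and $\omega_t=E_t/(1+\Tr E_t)$. Then
\[
\max\{0,\lambda_{\max}(\bar Y)\}\leq\frac1T\sum_{t=1}^T\ip{Y_t}{\omega_t}+\eta\Theta^2+\frac{\ln(1+d)}{\eta T}.
\]
\end{fact}

\begin{proof}
Let $w_t=1+\Tr E_t$. The Golden--Thompson inequality $\Tr e^{X+Y}\leq\Tr e^Xe^Y$ and the bound $e^x\leq1+x+x^2$ for $|x|\leq1$ give
\[
w_{t+1}\leq w_t\big(1+\eta\ip{Y_t}{\omega_t}+\eta^2\Theta^2\big)\leq w_t\exp\big(\eta\ip{Y_t}{\omega_t}+\eta^2\Theta^2\big).
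\]
It remains to note that $w_1=1+d$ and $w_{T+1}\geq\exp(\eta T\max\{0,\lambda_{\max}(\bar Y)\})$.
\end{proof}

We may assume that $\ell$ is a power of two. Let $\delta$ be the largest power of $1/2$ not exceeding $\epsilon/(11m)$, and set
\[
\kappa=\frac{4\ell}{\delta^2},\qquad\Theta=2\kappa,\qquad\tau=\frac{\delta}{\ell\Theta},\qquad\eta=\frac{\delta}{\ell\Theta^2}.
\]
Let $T$ be the least power of two with $T\geq\ell(1+m\log_2N)/(\eta\delta)$. Note that $T\leq\lambda^{O(1)}$.

We define a procedure by induction on the number $j$ of phases that remain to be played. Its input is a dyadic vector $\psi\in VMAB$ with $\norm\psi\leq1$, where $A$ and $B$ have dimension at most $N^{m-j}$. Its output is a dyadic cover $H^A$ for Alice and a dyadic cover $H^B$ for Bob, at that stage and with those memories, such that
\begin{align}\label{eq:invariant}
\norm{H^A},\norm{H^B}\leq 2/\delta\qquad\text{and}\qquad H^A[\psi]+H^B[\psi]\leq\norm\psi^2+11j\delta .
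\end{align}
The theorem is the case $j=m$, $\psi=\psi_0$. For $j=0$ the procedure returns $H^A=I-\Pi$ and $H^B=\Pi$.

\paragraph{The procedure.}
Let $j\geq1$. By symmetry, assume that the next phase belongs to Alice. Number its moves $1,\dots,q$, where $q\leq \ell$, and relabel the corresponding unitaries as $G_1,\dots,G_q$. Put $W=VB$ and let $A'$ be a copy of $WM$, so that $\dim A'\leq N^{m-j+1}\leq N^m$. For $t=1,\dots,T$ in turn we carry out four steps, which produce Hermitian operators $Y_{t,1},\dots,Y_{t,q}$ on $WM$.

\begin{enumerate}
\item \emph{Announcements.} For each $i\leq q$, let $\omega_{t,i}$ be the matrix of Fact \ref{fact:mw} formed from $Y_{1,i},\dots,Y_{t-1,i}$. Compute a dyadic vector $\phi_{t,i}\in WMA'$ of norm at most one whose marginal on $WM$ is within $\tau$ of $\omega_{t,i}$ in trace norm.

\item \emph{Bets and moves.} Put $\chi_{t,1}=\psi$ and $\chi_{t,i+1}=G_i\phi_{t,i}$. Apply Proposition \ref{prop:duality} to $\chi_{t,i}$ and $\phi_{t,i}$. This gives a Hermitian contraction $F_{t,i}$ on $W$ and a contraction $K_{t,i}$ into $MA'$, defined on $MA$ if $i=1$ and on $MA'$ otherwise. With $e_{t,i}=\norm{K_{t,i}\chi_{t,i}-\phi_{t,i}}$, they satisfy
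\begin{align}\label{eq:step2}
e_{t,i}^2\leq F_{t,i}[\phi_{t,i}]-F_{t,i}[\chi_{t,i}]+\tau .
\end{align}

\item \emph{Continuation.} Put $K_t=G_qK_{t,q}\cdots G_1K_{t,1}$ and $\psi_t=K_t\psi$. Call the procedure for the remaining $j-1$ phases at $\psi_t$. It returns $H^A_t$ on $VMA'$ and $H^B_t$ on $VMB=WM$.

\item \emph{Feedback.} Put $Z_{t,i}=\kappa F_{t,i}$ for $i\leq q$ and $Z_{t,q+1}=H^B_t$, and let
\[
Y_{t,i}=G_i^*Z_{t,i+1}G_i-Z_{t,i}\qquad(i\leq q).
\]
Since $2/\delta\leq\kappa$, we have $\norm{Y_{t,i}}\leq\Theta$.
\end{enumerate}

After the loop, define
\begin{gather*}
c_i=\frac1T\sum_tY_{t,i}[\phi_{t,i}]+\frac{3\delta}{\ell},\qquad \widehat H^B=\bar Z_1+(c_1+\dots+c_q)I,\\
\widehat H^A=\frac1T\sum_t\big(K_t^*H^A_tK_t+I-K_t^*K_t\big).
\end{gather*}
With $g$ as in Proposition \ref{prop:covers}(iv), return dyadic matrices $H^A$ and $H^B$ such that
\begin{align}\label{eq:truncate}
g(\widehat H^A)\leq H^A\leq g(\widehat H^A)+\delta I,\qquad g(\widehat H^B)\leq H^B\leq g(\widehat H^B)+\delta I .
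\end{align}

\paragraph{The outputs are covers.}
Apply Proposition \ref{prop:covers}(ii) to the moves $q,q-1,\dots,1$ of Alice. Because the $G_i$ are unitary, the resulting cover is $K_t^*H^A_tK_t+I-K_t^*K_t$. By item (i), $\widehat H^A$ is a cover for Alice.

For Bob, note that $|\ip{Y_{t,i}}{\omega_{t,i}}-Y_{t,i}[\phi_{t,i}]|\leq\Theta\tau=\delta/\ell$. Each of the two error terms in Fact \ref{fact:mw} is also at most $\delta/\ell$. Hence
\begin{align}\label{eq:ci}
c_i\geq0\qquad\text{and}\qquad\bar Y_i\leq c_iI .
\end{align}
Put $\Lambda_i=\bar Z_i+(c_i+\dots+c_q)I$ for $i\leq q$, and $\Lambda_{q+1}=\bar Z_{q+1}$. The last of these operators is an average of covers for Bob, so it is a cover at the end of the phase. For $i\leq q$ the operator $\Lambda_i$ acts on $W$ alone, and (\ref{eq:ci}) gives
\[
G_i^*\Lambda_{i+1}G_i=\bar Z_i+\bar Y_i+(c_{i+1}+\dots+c_q)I\leq\Lambda_i .
\]
By item (iii) and backward induction, $\widehat H^B=\Lambda_1$ is a cover for Bob. Items (iv) and (i) now show that $H^A$ and $H^B$ are covers. Their norms are at most $1/\delta+1+\delta\leq2/\delta$.

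\paragraph{The prices.}
Fix $t$. Since $Y_{t,i}[\phi_{t,i}]=Z_{t,i+1}[\chi_{t,i+1}]-Z_{t,i}[\phi_{t,i}]$, rearranging the sum and using (\ref{eq:step2}) gives
\begin{align}
Z_{t,1}[\psi]+\sum_{i=1}^qY_{t,i}[\phi_{t,i}]
&=H^B_t[\chi_{t,q+1}]-\kappa\sum_{i=1}^q\big(F_{t,i}[\phi_{t,i}]-F_{t,i}[\chi_{t,i}]\big)\notag\\
&\leq H^B_t[\chi_{t,q+1}]-\kappa\sum_{i=1}^qe_{t,i}^2+\frac\delta2 .\label{eq:telescope}
\end{align}
We have $\norm{G_iK_{t,i}\chi_{t,i}-\chi_{t,i+1}}=e_{t,i}$, and every $G_iK_{t,i}$ is a contraction. Therefore $\norm{\psi_t-\chi_{t,q+1}}\leq\sum_ie_{t,i}$, and the square of this distance is at most $\ell\sum_ie_{t,i}^2$. As $(1+1/\delta)(2/\delta)\ell\leq\kappa$, inequality (\ref{eq:relative}) yields
\[
H^B_t[\chi_{t,q+1}]\leq(1+\delta)H^B_t[\psi_t]+\kappa\sum_{i=1}^qe_{t,i}^2 .
\]
Thus (\ref{eq:telescope}) is at most $(1+\delta)H^B_t[\psi_t]+\delta/2$. We average over $t$ and use $c_i\geq0$ and $\norm\psi\leq1$ to obtain
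\[
\widehat H^B[\psi]\leq\bar Z_1[\psi]+\sum_{i=1}^qc_i\leq\frac{1+\delta}{T}\sum_tH^B_t[\psi_t]+4\delta .
\]
On the other hand,
\[
0\leq\widehat H^A[\psi]=\frac1T\sum_t\big(H^A_t[\psi_t]+\norm\psi^2-\norm{\psi_t}^2\big).
\]
Write $u=\norm\psi^2+11(j-1)\delta\leq2$. The induction hypothesis (\ref{eq:invariant}) at the vectors $\psi_t$ gives $\widehat H^A[\psi]+\widehat H^B[\psi]\leq(1+\delta)u+4\delta$. By (\ref{eq:truncate}) and $g(x)\leq(1+\delta)x$,
\[
H^A[\psi]+H^B[\psi]\leq(1+\delta)^2u+4\delta(1+\delta)+2\delta\leq u+10\delta+6\delta^2\leq u+11\delta .
\]
This establishes (\ref{eq:invariant}) for $j$.

\paragraph{The size and depth.}
All spaces have dimension $N^{O(m)}$. In step 1, put $P=\exp(\frac\eta2\sum_{s<t}Y_{s,i})$. The matrix $Q=P/(1+\norm P_2^2)^{1/2}$, read as a vector in $(WM)\otimes A'$, has marginal $\omega_{t,i}$ and norm less than one. The exponent has norm at most $\eta T\Theta\leq\lambda^{O(1)}$, and the map $P\mapsto Q$ is $1$-Lipschitz for $\norm\cdot_2$. By Fact \ref{fact:fast}, after shrinking slightly and rounding, we obtain a dyadic vector of norm at most one within $\tau/2$ of $Q$. Its marginal is within $\tau$ of $\omega_{t,i}$, as required.

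Step 2 is covered by Proposition \ref{prop:duality}. For (\ref{eq:truncate}), the matrices $\widehat H^A$ and $\widehat H^B$ have norm $\lambda^{O(1)}$, and we use Fact \ref{fact:fast} to approximate $g(\cdot)+\frac\delta2I$ within $\frac\delta2$. All other operations are exact sums and products. The rounded objects need $O(m\log N+\log\lambda)$ bits per entry. The vector passed to the next call gains $O(\ell(b+m\log N+\log\lambda))$ bits, so all entries have $\lambda^{O(1)}$ bits throughout.

Apart from the recursive call, one pass through the loop is therefore fast in $N^m$ and $\lambda$. It has depth $\lambda^{O(1)}$ and size $(\lambda N^m)^{O(1)}$, and so has the computation after the loop. Each call makes $T\leq\lambda^{O(1)}$ further calls, and the recursion has $m$ levels. The total depth is $\lambda^{O(m)}$ and the total size is $(\lambda N)^{O(m)}$. A gate is named by the list of loop counters and by its name within one of the uniform subcircuits, so the whole family is uniform.

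\subsection{Proof of Proposition \ref{prop:upper}}

On inputs of length $n$ we have $m\leq2r(n)$, and $\ell$, $b$ and $\log N$ are bounded by polynomials in $n$. The data of the game are obtained from products of polynomially many gate matrices, so they can be computed from the input in polynomial depth and exponential size. Apply Corollary \ref{cor:value} with $\epsilon$ equal to half the gap between the thresholds, and accept if $\hat v$ is at least the upper threshold. This decides the language. Since $\lambda\leq n^{O(1)}$, the depth is $n^{O(r)}$ and the size is $2^{n^{O(1)}}$.

\subsection{Proof of Theorem \ref{thm:constant}}

For constant $r$, the result of Feige and Kilian, the inclusions (\ref{eq:inclusions}), Proposition \ref{prop:upper} and the result of Borodin give
\[
\PSPACE\subseteq\RG[r]\subseteq\QRG[r]\subseteq\QRG^*[r]\subseteq\PAR[r]\subseteq\PSPACE .
\]
A game with $k\geq2$ turns can simulate one round, and it can be played in $\lceil k/2\rceil$ rounds. This proves the last assertion.

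\subsection{Proof of Proposition \ref{prop:lower}}

The test with curves and lines below is that of Feige and Kilian (1997); see also Canetti et al.\ (2013). The polynomials are of the kind used by Goldwasser et al.\ (2015).

\paragraph{The polynomials.}
Let $L\in\PAR[r]$ and fix an input $x$ of length $n$. We may assume that the circuit consists of input gates, constants and NAND gates, and that its depth is less than $n^{cr}$ for a constant integer $c$. We may also assume that its gates have names in $\{0,1\}^p$, with $p$ polynomial in $n$, and that the output gate is $0^p$.

Let $\theta(z,u,u')$ be $1$ if $z$ is a NAND gate with ordered predecessors $u,u'$, and $0$ otherwise. Let $\iota(z)$ be the value of $z$ if it is an input or constant gate, and $0$ otherwise. Define $w_0=0$ and
\[
w_{t+1}(z)=\iota(z)+\sum_{u,u'\in\{0,1\}^p}\theta(z,u,u')\big(1-w_t(u)w_t(u')\big).
\]
For $t=n^{cr}$, the number $w_t(0^p)$ is the output of the circuit. Put $S=(2p+2)n^{cr}$. Since $r\leq2(r-1)$, there is a polynomial $\mu=\mu(n)$ with $S\leq\mu^{r-1}$. Let $\FF$ be a prime field of polynomial size with $|\FF|\geq100pr\mu+2$. The multilinear extensions $\tilde\theta$ and $\tilde\iota$ over $\FF$ can be evaluated in polynomial space.

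We define polynomials $P_0=0,P_1,\dots,P_S$ in $\xi=(z,u,u')\in\FF^{3p}$, in blocks of $2p+2$ steps. A block starts from the multilinear extension $P(z,u,u')=\tilde w_t(z)$. Its first step forms
\[
\tilde\theta(z,u,u')\big(1-P(u,0,0)P(u',0,0)\big).
\]
Each of the next $2p$ steps sums over the values $0$ and $1$ of one coordinate of $(u,u')$, and the last step adds $\tilde\iota(z)$. The result is multilinear in $z$ and agrees with $w_{t+1}$ on $\{0,1\}^p$, so it is $\tilde w_{t+1}(z)$. Every $P_s$ has total degree at most $5p$, and $P_S(0)$ is $1$ if $x\in L$ and $0$ otherwise. Moreover,
\begin{align}\label{eq:recurrence}
P_{s+1}(\xi)=R_s\big(\xi,P_s(\pi^0_s(\xi)),P_s(\pi^1_s(\xi))\big),
\end{align}
where, given $x$ and $s$ in binary, the maps $\pi^0_s$ and $\pi^1_s$ are computable in polynomial time and $R_s$ is computable in polynomial space.

\paragraph{The game.}
Independently for each level $0<s<S$, consider the following random objects. The line $D_s\colon\FF\to\FF^{3p}$ is a uniformly random map of degree at most one. Independently of it, $a_s$ is uniform on $\FF\setminus\{0,1\}$, and $b_s$ is then uniform on $\FF\setminus\{a_s\}$. Put $\xi_s=D_s(b_s)$ and $\xi_S=0$. Let $C_s\colon\FF\to\FF^{3p}$ be the curve of degree at most two with
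\[
C_s(0)=\pi^0_s(\xi_{s+1}),\qquad C_s(1)=\pi^1_s(\xi_{s+1}),\qquad C_s(a_s)=D_s(a_s).
\]
The referee samples these objects only when they are needed, which happens for polynomially many levels.

To \emph{query} level $s$, the referee sends $(s,C_s)$ to Alice and $(s,D_s)$ to Bob. They answer with univariate polynomials $f_s$ and $g_s$ of degrees at most $10p$ and $5p$, and a malformed answer is read as zero. The level is \emph{agreed} if $f_s(a_s)=g_s(a_s)$, and \emph{disputed} otherwise. By convention, level $0$ is agreed with $f_0=0$, and level $S$ is disputed.

The referee maintains an agreed level $\lo$ and a disputed level $\hi>\lo$, initially $0$ and $S$. In each of the first $r-1$ rounds, the referee queries fewer than $\mu$ levels strictly between them, so as to cut the interval into pieces of length at most $\lceil(\hi-\lo)/\mu\rceil$. The new interval is the first piece whose lower end is agreed and whose upper end is disputed. No level is queried twice, and after these rounds $\hi=\lo+1$.

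Put $y=g_{\hi}(b_{\hi})$ if $\hi<S$, and $y=0$ if $\hi=S$. In the last round Alice defends the statement
\begin{align}\label{eq:final}
y\neq R_{\lo}\big(\xi_{\hi},f_{\lo}(0),f_{\lo}(1)\big),
\end{align}
and Bob opposes it. The statement can be decided in polynomial space. The referee sends it to both players together with the questions of the one-round game of Feige and Kilian, using fresh coins, and names the winner of that game.

\paragraph{The case $x\in L$.}
Alice answers $f_s=P_s\circ C_s$. By (\ref{eq:recurrence}), the right-hand side of (\ref{eq:final}) is $P_{\hi}(\xi_{\hi})$. If $\hi=S$, it equals $1$ and the statement is true. Otherwise level $\hi$ was queried and disputed. Since $f_s(a_s)=P_s(D_s(a_s))$ for every queried $s$, it follows that $g_{\hi}\neq P_{\hi}\circ D_{\hi}$.

The same identity shows that the queried levels and the answers of Bob in the first $r-1$ rounds are determined by his coins and by the pairs $(D_s,a_s)$. Given these, $b_{\hi}$ is uniform on $|\FF|-1$ values. So (\ref{eq:final}) fails with probability at most $5p/(|\FF|-1)\leq1/10$.

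\paragraph{The case $x\notin L$.}
Bob answers $g_s=P_s\circ D_s$. Then $y=P_{\hi}(\xi_{\hi})$, and this holds also when $\hi=S$. Given all the pairs $(a_s,b_s)$, the points $\xi_s$ and $D_s(a_s)$, for $0<s<S$, are independent and uniform. Given also the points $\xi_s$, the curves $C_s$ are therefore independent, and each is uniform among the curves of degree at most two with the prescribed values at $0$ and $1$. This description does not involve the $a_s$. Hence the family $(C_s)$ is independent of the family $(a_s)$.

Now $g_s(a_s)=P_s(C_s(a_s))$. So the levels queried in a round, and the answers of Alice in that round, are determined by her coins, by the curves, and by the numbers $a_{s'}$ of the levels queried in earlier rounds. Given these, $a_s$ is uniform on $|\FF|-2$ values for each newly queried $s$. If $f_s\neq P_s\circ C_s$, the level is then agreed with probability at most $10p/(|\FF|-2)$. There are at most $r\mu$ queries, so with probability at least $9/10$ every agreed level $s>0$ has $f_s=P_s\circ C_s$. In that event (\ref{eq:recurrence}) shows that the right-hand side of (\ref{eq:final}) is $P_{\hi}(\xi_{\hi})=y$, and the statement is false.

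In both cases the player who is right wins with probability at least $8/10$. Sampling the field elements with fair coins changes this by an exponentially small amount. Hence $L\in\RG[r]$.

\subsection{Proof of Theorem \ref{thm:rounds} and Corollary \ref{cor:speedup}}

The theorem follows from (\ref{eq:inclusions}) and Propositions \ref{prop:upper} and \ref{prop:lower}. A language as in the corollary belongs, by Proposition \ref{prop:upper}, to $\PAR[Cr]$ for some constant integer $C$. This class equals $\PAR[r]$, which is contained in $\RG[r]$ by Proposition \ref{prop:lower}.

\section*{References}
\begingroup
\setlength{\parindent}{0pt}
\setlength{\parskip}{6pt}

Arora, S., Kale, S. (2016). A combinatorial, primal-dual approach to semidefinite programs. \textit{Journal of the ACM}, 63, article 12.

Borodin, A. (1977). On relating time and space to size and depth. \textit{SIAM Journal on Computing}, 6, 733--744.

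Borodin, A., Cook, S., Pippenger, N. (1983). Parallel computation for well-endowed rings and space-bounded probabilistic machines. \textit{Information and Control}, 58, 113--136.

Burch, N., Johanson, M., Bowling, M. (2014). Solving imperfect information games using decomposition. \textit{Proceedings of the 28th AAAI Conference on Artificial Intelligence}, 602--608.

Canetti, R., Riva, B., Rothblum, G.\ N. (2013). Refereed delegation of computation. \textit{Information and Computation}, 226, 16--36.

De Meyer, B. (1996). Repeated games, duality and the central limit theorem. \textit{Mathematics of Operations Research}, 21, 237--251.

Feige, U., Kilian, J. (1997). Making games short. \textit{Proceedings of the 29th ACM Symposium on Theory of Computing}, 506--516.

Goldwasser, S., Kalai, Y.\ T., Rothblum, G.\ N. (2015). Delegating computation: interactive proofs for Muggles. \textit{Journal of the ACM}, 62, article 27.

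Gutoski, G. (2013). Interactive proofs with competing teams of no-signaling provers. \textit{Chicago Journal of Theoretical Computer Science}, article 7.

Gutoski, G., Watrous, J. (2007). Toward a general theory of quantum games. \textit{Proceedings of the 39th ACM Symposium on Theory of Computing}, 565--574.

Gutoski, G., Wu, X. (2013). Parallel approximation of min-max problems. \textit{Computational Complexity}, 22, 385--428.

Jain, R., Ji, Z., Upadhyay, S., Watrous, J. (2011). QIP = PSPACE. \textit{Journal of the ACM}, 58, article 30.

Koller, D., Megiddo, N. (1992). The complexity of two-person zero-sum games in extensive form. \textit{Games and Economic Behavior}, 4, 528--552.

Nascimento, L. (2023). Bounded arbitrage and nearly rational behavior. \textit{Economic Theory}, doi:10.1007/s00199-023-01515-y.

Powers, R.\ T., St{\o}rmer, E. (1970). Free states of the canonical anticommutation relations. \textit{Communications in Mathematical Physics}, 16, 1--33.

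Uhlmann, A. (1976). The ``transition probability'' in the state space of a $*$-algebra. \textit{Reports on Mathematical Physics}, 9, 273--279.

\endgroup

\end{document}
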